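\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\title{On the shifted convolution problem\\ with algebraic twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the twisted shifted convolution sum
\[
\sum_{n\sim N}t_{1}(n)t_{2}(n+f)K(n),
\]
where $t_{1}$ and $t_{2}$ are the Hecke eigenvalues of two fixed cusp forms, holomorphic or not, and $K$ is a trace function to a prime or squarefree modulus $q$. Under a mild condition on $K$, satisfied for instance by all hyper-Kloosterman sums, we save a power of $N$ throughout the range $N^{\eta}\leq q\leq N^{1-\eta}$, uniformly for $0\leq f\leq N$. Spectral theory and the functional equation stop at $q=N^{1/2}$. For $f=0$ the sum may thus be almost as short as the fourth root of the conductor. The same length is reached for a single cusp form twisted by hyper-Kloosterman sums, if the modulus has two factors of similar size. \\ \\
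\textbf{Mathematics Subject Classification (2020):} Primary 11F30; Secondary 11T23, 11L05. \\
\textbf{Keywords:} The shifted convolution problem, trace functions, Hecke points.
\end{abstract}

\section{Introduction}

Let $t(n)$ be the Hecke eigenvalues of a cusp form for the full modular group. The sum of $t(n)t(n+f)$ over a long interval is known to have much cancellation (see e.g.\ Jutila \cite{Jutila}), and it is natural to ask how much survives when the sum is cut into short pieces. Suvitie \cite{Suvitie} studied this in mean. For a fixed shift $f\geq1$ and $L\leq N^{1-\varepsilon}$ her estimate is
\begin{equation}\label{mean}
\sum_{n\sim N}\bigg|\sum_{l\sim L}t(n+l)t(n+l+f)\bigg|^{2}\ll N^{2+\varepsilon},
\end{equation}
where $n\sim N$ means $N<n\leq 2N$. This is non-trivial when $L\geq N^{1/2+\varepsilon}$. In that range the cancellation therefore persists after inserting any bounded weight which varies slowly on intervals of length $L$.

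In the arithmetic form of the question the intervals are replaced by residue classes modulo $q$, each containing about $L=N/q$ terms. One then considers
\begin{equation}\label{sum}
\sum_{n\sim N}t_{1}(n)t_{2}(n+f)K(n)
\end{equation}
with a bounded weight $K$ of period $q$. The same threshold $L=N^{1/2}$ appears. For $f\neq0$ the natural limit of the spectral method is the bound $N^{1/2+\varepsilon}q$; for the divisor function this method has been worked out by Grimmelt and Merikoski \cite{GM}. For $f=0$ the twisted Rankin--Selberg $L$-functions have conductor $q^{4}$, and their functional equations yield cancellation when $N\geq q^{2+\varepsilon}$. If $K$ is a Dirichlet character, subconvexity \cite{MV} lowers the exponent $2$ somewhat.

The periodic weights met in applications are mostly trace functions of $\ell$-adic sheaves, such as Kloosterman sums or characters of rational functions. For a prime $q$, Fouvry, Kowalski and Michel \cite{FKM} proved cancellation in smooth sums of $t(n)K(n)$ of length $N\geq q^{3/4+\varepsilon}$, the conductor being $q^{2}$. Lin and Michel \cite{LM} reach $q^{2/3+\varepsilon}$ for suitably factorable moduli. On $GL_{3}$, where the conductor is $q^{3}$, the length $q^{4/3+\varepsilon}$ was attained in \cite{KLMS}, and $GL_{3}\times GL_{2}$ is treated in \cite{LMS}. All these lengths are well above the fourth root of the conductor, which is the range of Burgess for character sums.

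In this paper we obtain a power saving in \eqref{sum} from the length
\[
N=q^{1+\varepsilon}
\]
on, for general trace functions and for all shifts $0\leq f\leq N$ at once. Thus $L$ may be an arbitrarily small power of $N$, and for $f=0$ we arrive at the fourth root of the conductor.

We write \eqref{sum} in terms of the values of the forms at Hecke points, as in \cite{FKM}, and average along short pieces of a horocycle, as Venkatesh does in \cite{Venkatesh}. If the sum were large, then a certain operator built from $K$ would have many large singular values. A computation of traces shows that it has only few. Playing a multiplicity against a trace goes back to Sarnak and Xue \cite{SX}, and traces of words in representations of $SL_{2}(\Z/q\Z)$ were applied to Kloosterman sums by Pascadi \cite{Pascadi}. Our traces are exponential sums in a large number of variables, and we need full square root cancellation in them. We obtain it from an estimate of their moments, through the stratification principle of Xu \cite{Xu}, which was made uniform in the characteristic by Fouvry, Kowalski, Michel and Sawin \cite{FKMS}.

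\section{Results}

We write $e(x)=\exp(2\pi ix)$ and $\Gamma=SL_{2}(\Z)$. The letter $\varepsilon$ denotes an arbitrarily small positive number, which may change from line to line. Throughout, $t_{1}(n)$, $t_{2}(n)$ and $t(n)$ are the normalized Hecke eigenvalues of fixed Hecke cusp forms for $\Gamma$, holomorphic or non-holomorphic. Implied constants may depend on these forms. For an operator $A$ on a finite-dimensional Hilbert space, $\|A\|_{r}$ is the $\ell^{r}$-norm of the sequence of its singular values.

Let $p$ be a prime. We fix an isomorphism $\overline{\mathbb{Q}}_{\ell}\simeq\mathbb{C}$ for some prime $\ell\neq p$, and weights refer to it. A function $K_{p}$ on $\F_{p}$ is called a \textit{trace function of conductor at most} $C$ if $|K_{p}|\leq C$ and
\[
K_{p}(x)=\tr(\mathrm{Frob}_{x}\,|\,\cF),\qquad x\in U(\F_{p}),
\]
where $\cF$ is a lisse $\overline{\mathbb{Q}}_{\ell}$-sheaf on a dense open set $U\subset\A^{1}$ over $\F_{p}$, geometrically irreducible and pure of weight $0$. We require that the rank of $\cF$, the number of geometric points outside $U$ and the sum of the Swan conductors are all at most $C$. We call $K_{p}$ \textit{admissible for the shift} $f$ if at least one of the following holds:
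\begin{enumerate}[(a)]
\item the geometric monodromy group of $\cF$ is infinite;
\item $\cF$ is ramified at some point other than $0$, $-f$ and $\infty$;
\item $p\nmid f$, and $\cF$ is the rank one sheaf attached to $\chi(R_{1}(x))e(R_{2}(x)/p)$, where $\chi$ is a character, $R_{1},R_{2}$ are rational functions, and $R_{2}$ has a pole of order prime to $p$ at $0$ or at $-f$.
\end{enumerate}

Now let $q$ be squarefree, and let
\begin{equation}\label{K}
K(n)=\prod_{p|q}K_{p}(n),\qquad |K_{p}|\leq C.
\end{equation}
We denote by $q_{0}$ the product of those $p|q$ for which $K_{p}$ is \textit{not} an admissible trace function of conductor at most $C$.

Next we attach an operator to $K$ and $f$. Let $\PP=\prod_{p|q}\PP^{1}(\F_{p})$, the points being lines of row vectors. The group $\Gamma$ acts unitarily on $\ell^{2}(\PP)$ by
\[
(\pi(\gamma)F)(z)=F(z\gamma).
\]
For $\xi$ (mod $q$) let $\theta_{\xi}$ be the function which equals $q^{-1/2}e(\xi b/q)$ at the point $(1:b)$, for each $b$ (mod $q$), and vanishes elsewhere. These functions are orthonormal. We define
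\begin{equation}\label{D}
D\theta_{\xi}=K(\xi)\theta_{\xi+f},\qquad D_{\gamma}=\pi(\gamma)^{-1}D\pi(\gamma),
\end{equation}
with $D=0$ on the orthogonal complement of the $\theta_{\xi}$. The matrix $\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$ multiplies $\theta_{\xi}$ by $e(\xi b/q)$. Hence $D_{\gamma}$ depends, up to a factor of absolute value $1$, only on the bottom row of $\gamma$. Finally, for an integer $m\geq2$ we put $\nu=48m$ and
\[
S(\gamma_{1},\ldots,\gamma_{2\nu})=\tr\left(D_{\gamma_{1}}D_{\gamma_{2}}^{\ast}\cdots D_{\gamma_{2\nu-1}}D_{\gamma_{2\nu}}^{\ast}\right).
\]

The same definitions make sense over a finite extension $k$ of $\F_{p}$. Here $SL_{2}(k)$ acts on $\ell^{2}(\PP^{1}(k))$, we take $\theta_{\xi}(1:b)=|k|^{-1/2}\psi(\mathrm{Tr}_{k/\F_{p}}\xi b)$ for a fixed non-trivial character $\psi$ of $\F_{p}$, and $K$ is the trace function of $\cF$ over $k$, extended by zero outside $U(k)$. We denote the resulting trace by $S_{k}$. Its trivial bound is $O(|k|)$. Our first lemma shows that it is very seldom as large as $|k|^{1/2}$.

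\begin{lem}\label{moment}
Suppose that $\cF$ satisfies one of {\rm (a)--(c)} and that $0,-f\notin U$. Then
\[
\frac{1}{|SL_{2}(k)|^{2\nu}}\sum_{\gamma_{1},\ldots,\gamma_{2\nu}\in SL_{2}(k)}|S_{k}(\gamma_{1},\ldots,\gamma_{2\nu})|^{2m}\ll|k|^{m/2},
\]
with an implied constant independent of $k$.
\end{lem}

From this we pass to matrices whose bottom rows lie in a small square.

\begin{lem}\label{square}
Let $R$ be a positive integer with $R^{m/4}\geq q$, and let $\mathcal{B}\subset\Z^{2}$ be a product of two sets of $R$ consecutive integers. For each primitive $v\in\mathcal{B}$ let $|w_{v}|\leq1$, and let $\gamma_{v}\in\Gamma$ have the bottom row $v$. Then
\[
\bigg\|\sum_{v}w_{v}D_{\gamma_{v}}\bigg\|_{2\nu}\ll_{C,m,\varepsilon}q^{\varepsilon}q_{0}^{1/(2\nu)}R^{2}.
\]
\end{lem}

Our main result is the following.

\begin{thm}\label{main}
Let $0<\eta\leq1/2$ and $\delta=10^{-5}\eta^{2}$. Let $q$ be squarefree, $N^{\eta}\leq q\leq N^{1-\eta}$ and $0\leq f\leq N$. Let $K$ be as in \eqref{K}, with $q_{0}\leq N^{\eta/100}$. Then for every interval $I\subset(N,2N]$
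\[
\sum_{n\in I}t_{1}(n)t_{2}(n+f)K(n)\ll_{C,\eta}N^{1-\delta}.
\]
\end{thm}

For $r\geq2$ let
\[
\Kl_{r}(n;q)=q^{(1-r)/2}\sum_{x_{1}\cdots x_{r}\equiv n\ (\mathrm{mod}\ q)}e\left(\frac{x_{1}+\cdots+x_{r}}{q}\right).
\]
To a prime modulus this is a trace function of conductor $O_{r}(1)$ which satisfies (a), by Theorems 4.1.1 and 11.1 in \cite{Katz}. Taking one example for each of (a)--(c), we get

\begin{cor}\label{examples}
Let $q$ be a prime, $N^{\eta}\leq q\leq N^{1-\eta}$, $0\leq f\leq N$ and $q\nmid a$. The sum \eqref{sum} is $\ll_{r,\eta}N^{1-\delta}$ in each of the cases
\[
K(n)=\Kl_{r}(an;q);\qquad K(n)=\chi(n+a),\ q\nmid a-f;\qquad K(n)=e(a\overline{n}/q),\ q\nmid f.
\]
Here $\chi$ is any non-principal character modulo $q$, and in the last case the terms with $q|n$ are omitted.
\end{cor}

Thanks to the uniformity in the shift, we also obtain a result for a single form.

\begin{thm}\label{single}
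Let $q=q_{1}q_{2}$ be squarefree, with $q_{1}\leq N^{1-\eta}$ and $N^{\eta}\leq q_{2}\leq N^{1-\eta}$, and let $(a,q)=1$. Then
\[
\sum_{n\sim N}t(n)\Kl_{r}(an;q)\ll_{r,\eta}N^{1-\delta/3}.
\]
\end{thm}
For example, if $q$ is a product of two primes of the same order of magnitude, then there is a power saving from the length $N=q^{1/2+\varepsilon}$ on.

\begin{rem}
Lemma \ref{square} gives nothing beyond the trivial bound for the operator norm. What it says, for $q_{0}=1$, is that at most $O(q^{\varepsilon})$ singular values have size $\gg R^{2}$. This suffices because the operator will be applied to a whole family of nearly orthogonal vectors.
\end{rem}

\begin{rem}
Some condition on $K$ is needed, as the case $K=1$, $f=0$, $t_{1}=t_{2}$ shows, but we do not claim that ours is the weakest possible. If $p\nmid f$ and $p$ is large in terms of the degrees, then the only functions $\chi(R_{1}(n))e(R_{2}(n)/p)$ left out are those of the shape $c\chi_{1}(n)\chi_{2}(n+f)e(P(n)/p)$ with a polynomial $P$. We have not optimized $\delta$.
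\end{rem}

\begin{rem}
The algebraic nature of $K$ is essential in passing from Lemma \ref{moment} to Lemma \ref{square}. For an arbitrary bounded periodic weight, which would be the exact counterpart of \eqref{mean}, we prove nothing. Nor do we treat the range $N\leq q$, or the divisor function, whose automorphic form is unbounded.
\end{rem}

\section{Needed notation and auxiliary lemmas}

\subsection{Cusp forms}

Let $G=SL_{2}(\mathbb{R})$, equipped with a left invariant Riemannian metric, and give $\Gamma\backslash G$ its invariant probability measure. We write $\|g\|$ for the Euclidean norm of a matrix, and
\[
\mathsf{n}(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad \mathsf{a}(y)=\begin{pmatrix}y^{1/2}&0\\0&y^{-1/2}\end{pmatrix}.
\]
A Hecke cusp form lifts in the usual way to a function $\phi$ on $\Gamma\backslash G$. After scaling,
\begin{equation}\label{Fourier}
\phi(\mathsf{n}(x)\mathsf{a}(y))=\sum_{n\neq0}\frac{t(|n|)}{|n|^{1/2}}W(ny)e(nx).
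\end{equation}
For $y>0$ we have $W(y)=y^{1/2}K_{i\kappa}(2\pi y)$, with the $K$-Bessel function, if the form is non-holomorphic with spectral parameter $\kappa$. If it is holomorphic of weight $\kappa$, then $W(y)=y^{\kappa/2}e^{-2\pi y}$. In both cases there is $Y_{0}\geq1$ such that $W(y)\neq0$ for $y\geq Y_{0}$. As $\phi$ and its derivatives are bounded,
\begin{equation}\label{Lip}
\phi(g)\ll1,\qquad \phi(gu)-\phi(g)\ll\|u-1\|.
\end{equation}
The representation of $G$ generated by $\phi$ is tempered, since $\Gamma$ has no exceptional eigenvalues. So by \cite{CHH}
\begin{equation}\label{decay}
\int_{\Gamma\backslash G}\phi(g\mathsf{n}(x))\overline{\phi(g)}\,dg\ll(1+|x|)^{-1/2}.
\end{equation}
The Rankin--Selberg method gives, with room to spare,
\begin{equation}\label{RS}
\sum_{n\leq x}t^{2}(n)=cx+O(x^{2/3}).
\end{equation}

For a squarefree $q$, the cosets $\Gamma\sigma$ of integral matrices of determinant $q$ correspond bijectively to the points $z\in\PP$, by taking the row space of $\sigma$ modulo each $p|q$. Let $\sigma_{z}$ be a representative. For $z=(1:b)$ we may take $\sigma_{z}=\left(\begin{smallmatrix}1&b\\0&q\end{smallmatrix}\right)$. The Hecke operator
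\[
T_{q}F(g)=|\PP|^{-1}\sum_{z\in\PP}F(q^{-1/2}\sigma_{z}g)
\]
satisfies on $L^{2}(\Gamma\backslash G)$ the inequality
\begin{equation}\label{Hecke}
\left\|T_{q}F-\int F\right\|_{L^{2}}\ll q^{-1/4}\|F\|_{L^{2}}.
\end{equation}
Indeed the exponent $-1/2+7/64+\varepsilon$ is available; see \cite{COU} and Appendix 2 of \cite{Kim}.

We collect the values of $\phi$ at the Hecke points into a vector $\Lambda(g)\in\ell^{2}(\PP)$,
\[
\Lambda(g)(z)=|\PP|^{-1/2}\phi(q^{-1/2}\sigma_{z}g).
\]
From $\Gamma\sigma_{z}\gamma=\Gamma\sigma_{z\gamma}$ and \eqref{Lip} we have, for $\gamma\in\Gamma$,
\begin{equation}\label{Lambda}
\Lambda(\gamma g)=\pi(\gamma)\Lambda(g),\qquad\|\Lambda(g)\|\ll1,\qquad\|\Lambda(gu)-\Lambda(g)\|\ll\|u-1\|.
\end{equation}
Moreover $q^{-1/2}\sigma_{(1:b)}\mathsf{n}(x)\mathsf{a}(y)=\mathsf{n}((x+b)/q)\mathsf{a}(y/q)$, so \eqref{Fourier} gives
\begin{equation}\label{coeff}
\langle\Lambda(\mathsf{n}(x)\mathsf{a}(y)),\theta_{\xi}\rangle=\left(\frac{q}{|\PP|}\right)^{1/2}\sum_{\substack{n\equiv\xi\ (\mathrm{mod}\ q)\\ n\neq0}}\frac{t(|n|)}{|n|^{1/2}}W\left(\frac{ny}{q}\right)e\left(\frac{nx}{q}\right).
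\end{equation}

\subsection{Some useful lemmas}

We begin with the Riemann hypothesis in one variable, due to Deligne \cite{Deligne}.

\begin{lem}\label{RH}
Let $\mathcal{G}$ be lisse and pure of weight $0$ on a dense open set $V\subset\A^{1}$ over a finite field $k$. If $\mathcal{G}$ has no non-zero geometrically constant quotient, then its trace function sums to $O(|k|^{1/2})$ over $V(k)$. The constant depends only on the rank, the Swan conductors and the number of points outside $V$.
\end{lem}

The next lemma is a simple form of the Goursat--Kolchin--Ribet argument of Katz; compare \cite{FKM2}. By the \textit{slope} of an affine map $x\mapsto\lambda x+\mu$ we mean $\lambda\neq0$.

\begin{lem}\label{slopes}
Suppose that $\cF$ satisfies {\rm (a)}. There is a finite set $\mathcal{S}\subset\overline{\F}_{p}^{\times}$ with the following property. Let $\varphi_{1},\ldots,\varphi_{n}$ be affine maps with slopes $\lambda_{1},\ldots,\lambda_{n}$, and let each $\cF_{i}$ be $\varphi_{i}^{\ast}\cF$ or its dual. If $\cF_{1}\otimes\cdots\otimes\cF_{n}$ has a non-zero geometrically constant quotient, then $\lambda_{i}/\lambda_{1}\in\mathcal{S}$ for some $i\neq1$.
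\end{lem}

\begin{proof}
We work over $\overline{\F}_{p}$. The Lie algebra $\mathfrak{g}$ of the monodromy group of $\cF$ is non-zero, and it is semisimple by \cite{Deligne}, 1.3.9. The adjoint action makes it a lisse sheaf. Fix an irreducible subsheaf $\mathfrak{a}$. Being a non-zero ideal, it has rank at least $3$.

Under the assumption of the lemma, the dual of the irreducible sheaf $\cF_{1}$ is a quotient of $\cF_{2}\otimes\cdots\otimes\cF_{n}$. So the monodromy group of $\cF_{1}$ is a quotient of that of $\cF_{2}\oplus\cdots\oplus\cF_{n}$. Passing to Lie algebras, $\varphi_{1}^{\ast}\mathfrak{g}$ is a subquotient of $\bigoplus_{i\geq2}\varphi_{i}^{\ast}\mathfrak{g}$. Therefore $\mathfrak{a}\simeq(\varphi_{i}\varphi_{1}^{-1})^{\ast}\mathfrak{a}'$ for some $i\geq2$ and some constituent $\mathfrak{a}'$ of $\mathfrak{g}$. For a given $\mathfrak{a}'$, the affine maps with this property lie in one coset of the stabilizer of $\mathfrak{a}$. It remains to see that the stabilizer has only finitely many slopes.

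Let $\varphi^{\ast}\mathfrak{a}\simeq\mathfrak{a}$, where the slope $\lambda\neq1$ has order $d$. After a translation of the coordinate, $\varphi(x)=\lambda x$. An irreducible representation of a normal subgroup which is invariant under a finite cyclic quotient extends to the whole group. Hence $\mathfrak{a}$ is a pullback under the tame covering $x\mapsto x^{d}$. Consequently $d$ divides the number of singularities of $\mathfrak{a}$ in $\mathbb{G}_{m}$ and its Swan conductors at $0$ and $\infty$. These three numbers do not all vanish, because the tame fundamental group of $\mathbb{G}_{m}$ is abelian. So $d$ is bounded in terms of $\mathfrak{a}$.
\end{proof}

We use the notion of complexity of an $\ell$-adic complex from \cite{QST}. For a sheaf on an open subset of the line it is bounded in terms of the conductor. It remains bounded, uniformly in $p$, under tensor products, and under pullbacks and direct images with compact support along maps given by boundedly many polynomials of bounded degree (\cite{QST}, Sections 6 and 7). The degree of a variety means the sum of the degrees of its irreducible components. We have the following version of the stratification principle of \cite{Xu} and \cite{FKMS}.

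\begin{lem}[Xu]\label{Xu}
Let $X\subset\A^{n}$ be the complement of some coordinate hyperplanes over $\F_{p}$. Let $\mathcal{K}$ be a complex on $X$, mixed with integral weights and of complexity at most $c$, and let $F_{k}$ be its trace function over $k$. Suppose that
\[
\sum_{x\in X(k)}|F_{k}(x)|^{2m}\leq B|k|^{n+m/2}
\]
for some $B$ and all finite extensions $k$ of $\F_{p}$. Then there is a closed subvariety $Z\subset\A^{n}$ of codimension at least $m/2$ and degree $O(1)$, such that $F_{\F_{p}}(x)\ll1$ for all $x\in X(\F_{p})$ outside $Z$. The implied constants depend only on $c$ and $n$.
\end{lem}

\begin{proof}
We recall the argument, to make clear that $B$ plays no role. By repeated use of the effective generic lissity in \cite{QST}, Section 6, we split $X$ into $O(1)$ smooth connected strata $Y$ of degree $O(1)$, on which the cohomology sheaves of $\mathcal{K}$ are lisse of rank $O(1)$. On $Y$ their alternating sum is an integral combination $\sum n_{j}\mathcal{G}_{j}$ of distinct arithmetically irreducible lisse sheaves, with $n_{j}\neq0$. Each $\mathcal{G}_{j}$ is pure of integral weight by \cite{Deligne}, 3.4.1. If no weight is positive, then $F_{\F_{p}}\ll1$ on $Y$.

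Otherwise let $w\geq1$ be the largest weight. By the Riemann hypothesis and Schur's lemma, the sequence $|k|^{-\dim Y-w}\sum_{Y(k)}|F_{k}|^{2}$, indexed by the degree of $k$, has the mean value $\sum n_{j}^{2}\geq1$, the sum being over the constituents of weight $w$. By H\"older's inequality $\sum_{Y(k)}|F_{k}|^{2m}\gg|k|^{\dim Y+m}$ for infinitely many $k$. Hence $\dim Y\leq n-m/2$. We let $Z$ be the closure of the union of these strata.
\end{proof}

Finally we need the Schwartz--Zippel bound, which follows from B\'ezout's theorem by induction on the dimension.

\begin{lem}\label{SZ}
Let $Z\subset\A^{n}$ be a closed subvariety over a field, and let $A_{1},\ldots,A_{n}$ be subsets of the field with $R$ elements each. Then $Z$ has at most $(\deg Z)R^{\dim Z}$ points in $A_{1}\times\cdots\times A_{n}$.
\end{lem}

\section{Proofs of our results}

\subsection{Proof of Lemma \ref{moment}}

Put $Q=|k|$ and regard $f$ as an element of $k$. In this proof the implied constants may depend on $p$, $\cF$, $U$, $f$ and $m$, but not on $k$.

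Let $\Pi=\pi^{\otimes2m}$ and $\mathbf{D}=D^{\otimes m}\otimes\overline{D}^{\otimes m}$, where the bar conjugates the matrix entries in the standard basis. For an operator $A$ let $\Av(A)$ be the mean of $\Pi(\gamma)^{-1}A\Pi(\gamma)$ over $\gamma\in SL_{2}(k)$. As the matrices $\pi(\gamma)$ are real, the left hand side in the lemma equals $\|\Av(\mathbf{D})\|_{2\nu}^{2\nu}$. We have $\Av(\mathbf{D})=\Av(E)$, where $E$ is the corresponding mean of $\mathbf{D}$ over the diagonal matrices only. We shall show that $E$ is small outside the span of rather few basis vectors.

For $\bx\in k^{2m}$ write
\[
\Theta_{\bx}=\bigotimes_{i=1}^{m}\theta_{x_{i}}\otimes\bigotimes_{i=1}^{m}\overline{\theta}_{x_{m+i}},\qquad\mathbf{K}(\bx)=\prod_{i=1}^{m}K(x_{i})\overline{K(x_{m+i})},
\]
and let $\mathbf{1}=(1,\ldots,1)$. The matrix $\mathrm{diag}(\mu,1/\mu)$ maps $\theta_{\xi}$ to $\theta_{\xi/\mu^{2}}$. Thus, if $r(s)\leq2$ is the number of square roots of $s$ in $k$,
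\begin{equation}\label{E}
E\Theta_{\bx}=\frac{1}{Q-1}\sum_{s\neq0}r(s)\mathbf{K}(\bx/s)\Theta_{\bx+fs\mathbf{1}},
\end{equation}
and $E$ vanishes on the orthogonal complement of the $\Theta_{\bx}$. Consider the $Q\times Q$ matrix with zero diagonal and the other entries
\[
E_{\bx}(s',s)=\frac{r(s'-s)}{Q-1}\,\mathbf{K}\left(\frac{\bx+fs\mathbf{1}}{s'-s}\right),\qquad s,s'\in k.
\]
If $f\neq0$, this is the matrix of $E$ on the span of the vectors $\Theta_{\bx+fs\mathbf{1}}$. If $f=0$, then $\Theta_{\bx}$ is an eigenvector of $E$, and its eigenvalue is that of $E_{\bx}$ on the constant vector. In both cases $E$ is block diagonal, and the block containing $\Theta_{\bx}$ has operator norm at most $\beta(\bx)^{1/4}$, where
\[
\beta(\bx)=\|E_{\bx}\|_{4}^{4}.
\]
The function $\beta$ is constant on each block.

For $\bs=(s_{1},\ldots,s_{4})\in k^{4}$ we introduce the affine maps
\[
\varphi_{1}x=\frac{x+fs_{1}}{s_{2}-s_{1}},\quad\varphi_{2}x=\frac{x+fs_{3}}{s_{2}-s_{3}},\quad\varphi_{3}x=\frac{x+fs_{3}}{s_{4}-s_{3}},\quad\varphi_{4}x=\frac{x+fs_{1}}{s_{4}-s_{1}},
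\]
considering only quadruples for which no denominator vanishes. We put
\[
H_{\bs}(x)=K(\varphi_{1}x)\overline{K(\varphi_{2}x)}K(\varphi_{3}x)\overline{K(\varphi_{4}x)}.
\]
Then, with certain weights $0\leq\omega(\bs)\leq16$,
\[
\beta(\bx)=(Q-1)^{-4}\sum_{\bs}\omega(\bs)\prod_{i=1}^{m}H_{\bs}(x_{i})\overline{H_{\bs}(x_{m+i})},
\]
and therefore
\begin{equation}\label{dual}
\sum_{\bx}\beta(\bx)^{3m}\ll Q^{-12m}\sum_{\bs^{(1)},\ldots,\bs^{(3m)}}\bigg|\sum_{x\in k}\prod_{j=1}^{3m}H_{\bs^{(j)}}(x)\bigg|^{2m}.
\end{equation}

The inner summand is the trace function of a tensor product of $12m$ pullbacks of $\cF$ or its dual. Call the tuple $(\bs^{(j)})$ \textit{degenerate} if this product has a non-zero geometrically constant quotient. For all other tuples the $x$-sum is $O(Q^{1/2})$ by Lemma \ref{RH}. We claim that in a degenerate tuple, for every $j$,
\begin{itemize}
\item[($\ast$)] the quadruple $\bs=\bs^{(j)}$ lies in a set of $O(Q^{3})$ elements, which is either fixed or determined by $\bs^{(i)}$ for a single index $i\neq j$.
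\end{itemize}
Let $\varphi_{1},\ldots,\varphi_{4}$ be the maps belonging to this $\bs$, and let $\Sigma$ be the set of geometric points of $\A^{1}$ outside $U$.

In case (a), Lemma \ref{slopes} shows that $s_{2}-s_{1}$ equals an element of $\mathcal{S}$ times one of the other $12m-1$ denominators. This is a non-trivial linear equation for $\bs$, also when that denominator is $s_{2}-s_{3}$, $s_{4}-s_{3}$ or $s_{4}-s_{1}$.

In case (b), let $\cF$ be ramified at $z\neq0,-f,\infty$. The irreducible sheaf $\varphi_{1}^{\ast}\cF$ is ramified at
\[
\varphi_{1}^{-1}z=zs_{2}-(z+f)s_{1},
\]
and its dual is a quotient of the product of the other factors. One of them must then be ramified at the same point. Thus $\varphi_{1}^{-1}z=\varphi^{-1}z'$ for some $z'\in\Sigma$ and one of the other $12m-1$ maps $\varphi$. The left hand side involves both $s_{1}$ and $s_{2}$, and the right hand side at most one of them. So this equation is again non-trivial.

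In case (c), suppose that $R_{2}$ has a pole of order $d$ at $0$, with $p\nmid d$. Then $R_{2}(\varphi_{1}x)-R_{2}(\varphi_{4}x)$ has a pole of order $d$ at $x=-fs_{1}$, unless $(s_{2}-s_{1})^{d}=(s_{4}-s_{1})^{d}$. Such a pole makes the whole product, which has rank one, wildly ramified, unless $-fs_{1}=\varphi^{-1}z'$ for some $z'\in\Sigma$ and one of the remaining $12m-2$ maps $\varphi$. None of these maps involves $s_{1}$, and $f\neq0$. So each alternative confines $\bs$ as required. A pole at $-f$ is treated likewise, with $\varphi_{1}$, $\varphi_{2}$ and the point $x=-fs_{2}$. This proves ($\ast$).

Join each $j$ to the index $i$ supplied by ($\ast$), if there is one. There are $O(1)$ possibilities for these choices. Every component of the resulting graph has at most one cycle, so the graph is $3$-colourable and contains $m$ pairwise non-adjacent indices. After the other $2m$ quadruples have been fixed, each of these $m$ quadruples has $O(Q^{3})$ possible values. Hence there are $O(Q^{11m})$ degenerate tuples, and \eqref{dual} is $O(Q^{m})$. It follows that the set
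\[
\mathcal{Z}=\{\bx\in(k^{\times})^{2m}\;:\;\beta(\bx)>Q^{-1/12}\}
\]
has $O(Q^{5m/4})$ elements.

Let $P$ be the orthogonal projection onto the span of the $\Theta_{\bx}$ with $\bx\in\mathcal{Z}$. Since $K(0)=K(-f)=0$, no index with a zero coordinate occurs on either side of a non-zero term in \eqref{E}. Hence the block structure gives
\[
E=E_{0}+E_{1},\qquad E_{0}=PEP,\qquad\|E_{0}\|_{\infty}\ll1,\qquad\|E_{1}\|_{\infty}\leq Q^{-1/48}.
\]
As $\nu=48m$, we have
\[
\|\Av(E_{1})\|_{2\nu}^{2\nu}\leq(Q+1)^{2m}Q^{-2\nu/48}\ll1.
\]
Further, $\|\Av(E_{0})\|_{2\nu}^{2\nu}$ is the mean over the $\gamma_{i}$ of
\begin{equation}\label{word}
\tr\left(E_{0}\,P\Pi(g_{1})P\,E_{0}^{\ast}\,P\Pi(g_{2})P\cdots E_{0}^{\ast}\,P\Pi(g_{2\nu})P\right),\qquad g_{i}=\gamma_{i}\gamma_{i+1}^{-1},
\end{equation}
the indices being read cyclically. If $g$ is not upper triangular and $\xi\xi'\neq0$, then $Q\langle\pi(g)\theta_{\xi},\theta_{\xi'}\rangle$ is a Kloosterman sum over $k$ times a root of unity. Weil's bound yields
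\[
\|P\Pi(g)P\|_{2}^{2}\leq|\mathcal{Z}|^{2}(4/Q)^{2m}\ll Q^{m/2}.
\]
The product of the $g_{i}$ is $1$. So if they are not all upper triangular, then at least two of them are not, and \eqref{word} is $O(Q^{m/2})$ by H\"older's inequality for traces. They are all upper triangular for a proportion $(Q+1)^{1-2\nu}$ of the tuples, and then the bound $O(|\mathcal{Z}|)$ suffices. The lemma follows by the triangle inequality.

\subsection{Proof of Lemma \ref{square}}

By the Chinese remainder theorem, $\pi$ and $D$ are tensor products of the corresponding objects over the fields $\F_{p}$, $p|q$, formed with suitable characters $\psi$. Thus $S=\prod_{p|q}S_{p}$, and trivially $|S_{p}|\leq C^{2\nu}p$.

For each $p|q/q_{0}$ we remove the points $0$ and $-f$ from $U$. We then write $K_{p}$ as the sum of its restriction to $U(\F_{p})$ and a function supported on at most $C+2$ points. This splits $D$ into $O(q^{\varepsilon})$ operators, and it is enough to treat one of them.

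Put $n=4\nu$. Recall that $|S_{p}|$ depends only on the vector $\bv\in\F_{p}^{n}$ formed by the bottom rows, none of which is zero. We claim that for each $p|q/q_{0}$ there is a variety $Z_{p}\subset\A^{n}$ of codimension at least $m/2$ and degree $O(1)$, outside which $S_{p}\ll1$. Here and below the constants depend only on $C$, $m$ and $\varepsilon$. If $K_{p}$ is supported on at most $C+2$ points, then the operator has bounded rank and we take $Z_{p}$ empty.

Otherwise we cover the possible $\bv$ by $2^{2\nu}$ open sets $X$, on each of which a chosen entry of every row is non-zero. On $X$ the rows can be completed to matrices $\gamma_{i}\in SL_{2}$ by regular functions of bounded degree. Over $k$, the entry of $D$ at the pair of points $(1:b)$, $(1:b')$ is
\[
D(b,b')=\frac{1}{|k|}\sum_{\xi\in U(k)}K(\xi)\,\psi\left(\mathrm{Tr}_{k/\F_{p}}((\xi+f)b-\xi b')\right),
\]
and the other entries vanish. Therefore
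\[
S_{k}=\sum D(b_{1},b_{1}')D^{\ast}(b_{2},b_{2}')\cdots D^{\ast}(b_{2\nu},b_{2\nu}'),
\]
summed over the solutions of the equations $(1:b_{i}')\gamma_{i}=(1:b_{i+1})\gamma_{i+1}$. These equations define a closed subvariety of $X\times(U\times\A^{2})^{2\nu}$. Up to the factor $|k|^{-2\nu}$, the function $S_{k}$ is the sum, over its fibres above $X$, of the trace function of a pure sheaf of weight $0$ and bounded complexity. By the trace formula and \cite{Deligne}, 3.3, the functions $S_{k}$ are the trace functions of a single complex on $X$, which is mixed with integral weights and has bounded complexity. Lemma \ref{moment} gives the hypothesis of Lemma \ref{Xu}, and the claim follows.

For $d|q/q_{0}$ let $\mathcal{N}(d)$ be the number of $\bv\in\mathcal{B}^{2\nu}$ which reduce into $Z_{p}$ for every $p|d$. On expanding the trace we get
\begin{equation}\label{expand}
\bigg\|\sum_{v}w_{v}D_{\gamma_{v}}\bigg\|_{2\nu}^{2\nu}\ll q^{\varepsilon}q_{0}\sum_{d|q/q_{0}}d\,\mathcal{N}(d).
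\end{equation}
By Lemma \ref{SZ} we have $|Z_{p}(\F_{p})|\ll p^{n-m/2}$, whence
\[
\mathcal{N}(d)\ll q^{\varepsilon}R^{n}d^{-m/2}\qquad\textrm{for }d\leq R.
\]
For a prime $p>R$ the same lemma gives $\mathcal{N}(p)\ll R^{n-m/2}$. Any $d>R$ has either a prime factor exceeding $R$ or a divisor in $(R^{1/2},R]$, and so
\[
\mathcal{N}(d)\ll q^{\varepsilon}R^{n-m/4}\leq q^{\varepsilon-1}R^{n}\qquad\textrm{for }d>R.
\]
Thus \eqref{expand} is $\ll q^{\varepsilon}q_{0}R^{4\nu}$, as required.

\subsection{Proof of Theorem \ref{main}}

We may assume that $N$ is large. Let $\phi_{i}$, $W_{i}$ and $\Lambda_{i}$ belong to the form with eigenvalues $t_{i}(n)$, and let $Y_{0}$ serve for both forms. We choose
\[
y=\frac{Y_{0}q}{N},\qquad M=\lfloor N^{\eta/22}\rfloor,\qquad\rho=M^{-3},\qquad R=\lfloor\rho(yM)^{-1/2}\rfloor,\qquad m=\lceil12/\eta\rceil.
\]
Then $M^{22}\leq q$ and $\nu\leq600/\eta$. Also $R\gg N^{15\eta/44}$, so $R\geq N^{\eta/3}$ and $R^{m/4}\geq q$. Note that $\|D\|_{\infty}\leq\max|K|\ll N^{\varepsilon}$ and $|\PP|\ll qN^{\varepsilon}$.

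First we smooth the sum. Let $c_{i}(n)=t_{i}(|n|)|n|^{-1/2}W_{i}(ny/q)$ for $n\neq0$, let $c_{i}(0)=0$, and put
\[
b_{f}(\tau)=\sum_{n\in\Z}c_{1}(n)\overline{c_{2}(n+f)}K(n)e\left(\frac{n\tau y}{q}\right).
\]
Parseval's identity and \eqref{Lip} give $\sum|c_{i}(n)|^{2}\ll1$, so $b_{f}(\tau)\ll N^{\varepsilon}$. We replace the characteristic function of $I$ by a smooth function $V$ supported on $I$, which differs from it only within $NM^{-1/2}$ of the end points. By \eqref{RS} the error is $O(N^{1+\varepsilon}M^{-1/2})$. Since $W_{1}$ and $W_{2}$ do not vanish on $[Y_{0},3Y_{0}]$, we can write
\[
t_{1}(n)t_{2}(n+f)V(n)=Nc_{1}(n)\overline{c_{2}(n+f)}\Psi(ny/q),
\]
where $\Psi$ is smooth and supported on $[Y_{0},2Y_{0}]$, and its Fourier transform satisfies $\hat{\Psi}(\tau)\ll\min(1,|\tau|^{-1},M^{1/2}\tau^{-2})$. Hence by Fourier inversion
\begin{equation}\label{smooth}
\sum_{n\in I}t_{1}(n)t_{2}(n+f)K(n)\ll N^{1+\varepsilon}\left(M^{-1/2}+\max_{|\tau|\leq M}|b_{f}(\tau)|\right).
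\end{equation}

Fix $|\tau|\leq M$ and write $g_{x}=\mathsf{n}(x)\mathsf{a}(y)$, so that $g_{x}\mathsf{n}(\tau)=g_{x+\tau y}$. By \eqref{D} and \eqref{coeff},
\[
e\left(\frac{fx}{q}\right)\langle D\Lambda_{1}(g_{x}\mathsf{n}(\tau)),\Lambda_{2}(g_{x})\rangle
\]
\[
=\frac{q}{|\PP|}\sum_{n'\equiv n+f\ (\mathrm{mod}\ q)}c_{1}(n)\overline{c_{2}(n')}K(n)e\left(\frac{n\tau y}{q}\right)e\left(\frac{(n+f-n')x}{q}\right).
\]
This function of $x$ has period $1$ and the mean value $q\,b_{f}(\tau)/|\PP|$. Shifting $x$ by $jy$ and averaging over $1\leq j\leq M$, we obtain
\begin{equation}\label{identity}
b_{f}(\tau)=\frac{|\PP|}{qM}\sum_{j=1}^{M}e\left(\frac{fjy}{q}\right)\int_{0}^{1}e\left(\frac{fx}{q}\right)\langle D\Lambda_{1}(g_{x}\mathsf{n}(j+\tau)),\Lambda_{2}(g_{x}\mathsf{n}(j))\rangle\,dx.
\end{equation}

Next we sort the $x$ according to the position of $\Gamma g_{x}$. If the orbit of $x+iy$ contains a point of imaginary part greater than $M$, then $|cx+d|<(y/M)^{1/2}$ for some integers $d$ and $1\leq c<(yM)^{-1/2}$. Such $x\in[0,1]$ form a set of measure $O(1/M)$, and we discard them. The other points $\Gamma g_{x}$ lie in a compact set, all of whose elements have representatives $h$ with $\|h\|\ll M^{1/2}$. We select a maximal $\rho$-separated family of points $\Gamma h$ in this set. For $\gamma\in\Gamma$, $\gamma\neq1$, we have $\|h^{-1}\gamma h-1\|\gg1/M$. Hence the disjoint balls of radius $\rho/2$ about these points have measure $\gg\rho^{3}$, and the family has $O(\rho^{-3})$ members.

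Accordingly we partition the remaining $x$ into measurable sets $\mathcal{E}_{h}$, on which
\begin{equation}\label{cell}
g_{x}=\gamma_{x}hu_{x},\qquad\gamma_{x}\in\Gamma,\qquad\|u_{x}-1\|\ll\rho.
\end{equation}
For $|s|\leq2M$ we have $\|\mathsf{n}(-s)u_{x}\mathsf{n}(s)-1\|\ll M^{2}\rho=1/M$. So by \eqref{Lambda}
\[
\|\Lambda_{i}(g_{x}\mathsf{n}(s))-\pi(\gamma_{x})\Lambda_{i}(h\mathsf{n}(s))\|\ll1/M.
\]
We insert this in \eqref{identity} and apply Cauchy's inequality. With
\[
B_{h}=\int_{\mathcal{E}_{h}}e(fx/q)D_{\gamma_{x}}\,dx,
\]
which does not depend on $j$, the result is
\begin{equation}\label{cells}
b_{f}(\tau)\ll N^{\varepsilon}\sum_{h}\bigg(\frac{1}{M}\sum_{j=1}^{M}\|B_{h}^{\ast}\Lambda_{2}(h\mathsf{n}(j))\|^{2}\bigg)^{1/2}+\frac{N^{\varepsilon}}{M}.
\end{equation}

We now estimate $B_{h}$. Suppose that $x,x'\in\mathcal{E}_{h}$ give the same bottom row, so that $\gamma_{x'}=\mathsf{n}(b)\gamma_{x}$ for an integer $b$. Then \eqref{cell} implies $\mathsf{n}((x'-x-b)/y)=u_{x}^{-1}u_{x'}$, whence $x'-x-b\ll\rho y$. Thus each bottom row $v$ occurs on a set of measure $O(\rho y)$, and
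\[
B_{h}=\sum_{v}w_{v}D_{\gamma_{v}},\qquad w_{v}\ll\rho y.
\]
Comparing the bottom rows in \eqref{cell}, we see that the $v$ which occur lie in an ellipse
\[
|vh-(0,y^{-1/2})|\ll\rho y^{-1/2}
\]
of area $O(\rho^{2}/y)$. Divide the plane into squares of side $R$. As $R\|h\|\ll\rho y^{-1/2}$, the squares which meet the ellipse are contained in a bounded dilate of it, and their number is $O(\rho^{2}y^{-1}R^{-2})$. Applying Lemma \ref{square} to each of them gives
\begin{equation}\label{B}
\|B_{h}\|_{2\nu}\ll\rho^{3}N^{\varepsilon}q_{0}^{1/(2\nu)}.
\end{equation}

It remains to show that the vectors $\Lambda_{2}(h\mathsf{n}(j))$ are nearly orthogonal. The inner product of those with indices $j$ and $j'$ equals $T_{q}F(h)$, where
\[
F(g)=\phi_{2}(g\mathsf{n}(j))\overline{\phi_{2}(g\mathsf{n}(j'))}.
\]
We have $F(gu)-F(g)\ll M^{2}\|u-1\|$, and $T_{q}F$ inherits this bound. We compare $T_{q}F(h)$ with its mean over the ball of radius $\rho$ about $\Gamma h$ and use \eqref{Hecke}. This gives
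\[
T_{q}F(h)-\int F\ll M^{2}\rho+\rho^{-3/2}q^{-1/4}\ll\frac{1}{M}.
\]
By \eqref{decay} the inner product is therefore $O((1+|j-j'|)^{-1/2})$, and the Gram matrix of the $M$ vectors has norm $O(M^{1/2})$. In other words, the positive operator
\[
A=\frac{1}{M}\sum_{j=1}^{M}\langle\,\cdot\,,\Lambda_{2}(h\mathsf{n}(j))\rangle\Lambda_{2}(h\mathsf{n}(j))
\]
satisfies $\|A\|_{\infty}\ll M^{-1/2}$. Clearly $\|A\|_{1}\ll1$. By H\"older's inequality for traces, the mean over $j$ in \eqref{cells} is
\[
\tr(B_{h}B_{h}^{\ast}A)\leq\|B_{h}\|_{2\nu}^{2}\|A\|_{1}^{1-1/\nu}\|A\|_{\infty}^{1/\nu}\ll\|B_{h}\|_{2\nu}^{2}M^{-1/(2\nu)}.
\]
Using \eqref{B} and summing over the $O(\rho^{-3})$ points $h$, we find
\[
b_{f}(\tau)\ll N^{\varepsilon}\left(q_{0}M^{-1/2}\right)^{1/(2\nu)}.
\]
Finally
\[
\frac{1}{2\nu}\left(\frac{\eta}{44}-\frac{\eta}{100}\right)\geq\frac{\eta}{1200}\cdot\frac{7\eta}{550}>10^{-5}\eta^{2},
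\]
and the theorem follows from \eqref{smooth}.

\subsection{Proof of Theorem \ref{single}}

We use the $q$-analogue of van der Corput's method, due to Heath-Brown \cite{HB}. By twisted multiplicativity $\Kl_{r}(an;q)=\Kl_{r}(a_{1}n;q_{1})\Kl_{r}(a_{2}n;q_{2})$ with $(a_{i},q_{i})=1$. Put $z_{n}=t(n)\Kl_{r}(a_{2}n;q_{2})$ for $n\sim N$ and $z_{n}=0$ otherwise, and let $J=\lfloor N^{\eta/100}\rfloor$. We shift $n$ by $jq_{1}$, average over $1\leq j\leq J$, and remove the factor of period $q_{1}$ by Cauchy's inequality. This gives
\begin{equation}\label{vdC}
\bigg|\sum_{n\sim N}t(n)\Kl_{r}(an;q)\bigg|^{2}\ll\frac{N^{1+\varepsilon}}{J}\sum_{0\leq j<J}\bigg|\sum_{n}z_{n}\overline{z_{n+jq_{1}}}\bigg|.
\end{equation}
The inner sum for $j=0$ is $O(N^{1+\varepsilon})$. For $j\geq1$ it has the form considered in Theorem \ref{main}, with the modulus $q_{2}$, the shift $f=jq_{1}\leq N$ and
\[
K_{p}(x)=\Kl_{r}(a_{p}x;p)\overline{\Kl_{r}(a_{p}(x+f);p)},\qquad p\nmid a_{p}.
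\]

Let $p\nmid j$, so that $p\nmid f$. Then $K_{p}$ comes from the sheaf $\mathcal{G}\otimes\mathcal{G}'^{\vee}$, where $\mathcal{G}$ is a Kloosterman sheaf and $\mathcal{G}'$ is its translate by $f$. By \cite{Katz} the geometric monodromy group of $\mathcal{G}$ is connected and almost simple, and the inertia at $0$ acts through non-trivial unipotent elements. So every non-trivial constituent of $\mathrm{End}\,\mathcal{G}$ is ramified at $0$, whereas $\mathrm{End}\,\mathcal{G}'$ is lisse there. These two sheaves thus share only the trivial constituent, which occurs once in each. Hence $\mathcal{G}\otimes\mathcal{G}'^{\vee}$ is geometrically irreducible. Its local monodromy at $0$ is infinite, so it satisfies (a), and its conductor is $O_{r}(1)$.

Consequently $q_{0}\leq j\leq N^{\eta/100}$, and Theorem \ref{main} applies. The right hand side of \eqref{vdC} is then $\ll N^{2+\varepsilon}(J^{-1}+N^{-\delta})$, which completes the proof.

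\end{document}
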